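# Approximate and exact representations of lattices on Euclidean buildings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every lattice $\Gamma$ on a thick, locally finite, irreducible Euclidean building of dimension at least two is Ulam stable. A map $\Gamma\to U(k)$ that is multiplicative up to a small error $\epsilon$ lies uniformly within $C\epsilon$ of a representation, where $C$ is an absolute constant. We also prove that the second bounded cohomology of $\Gamma$ vanishes with all unitary coefficients. Stability and vanishing were known for lattices in algebraic groups. Our argument uses no ambient group, and so it settles both questions for exotic buildings. We view an approximate representation as an approximate cocycle, round it to exact cocycles over several boundaries by averaging projections, and glue the results.

*2020 Mathematics Subject Classification.* Primary 20E42, 20J06; Secondary 22D40, 39B82.

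## 1 Introduction

### 1.1 Context and problem statement

An *$\epsilon$-representation* of a group $\Gamma$ is a map $\varphi:\Gamma\to U(k)$ such that
$$\|\varphi(\gamma\gamma')-\varphi(\gamma)\varphi(\gamma')\|\le\epsilon\qquad\text{for all }\gamma,\gamma'\in\Gamma .$$
One way to obtain such a map is to perturb a true representation. The group is *Ulam stable* if, for the operator norm and with bounds independent of $k$, there is no other way when $\epsilon$ is small. Amenable groups are Ulam stable [15], and non-abelian free groups are not [8].

The linear counterpart of this property is the vanishing of the second bounded cohomology $H^2_b(\Gamma;V)$, for $V$ a unitary representation. With trivial coefficients, vanishing implies that every quasimorphism is at bounded distance from a homomorphism.

**1.1.1 Lattices in algebraic groups.** Let $\Gamma$ be a lattice in a simple algebraic group of rank at least two over a non-archimedean local field. Burger and Monod proved that $H^2_b(\Gamma;V)$ vanishes [6, 7]. Glebsky, Lubotzky, Monod, and Rangarajan proved that $\Gamma$ is Ulam stable [11]. Both arguments transfer the problem to the ambient group and then use its subgroups.

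**1.1.2 Exotic buildings.** The lattices above act on Euclidean buildings. By Tits' classification, all thick, locally finite, irreducible Euclidean buildings of dimension at least three are of algebraic origin [24, 26]. In dimension two there are others, called *exotic*, and some of them carry cocompact lattices [9].

Exotic lattices resemble arithmetic ones in several ways. In type $\tilde A_2$, the cocompact ones have strong property (T) [17] and satisfy a normal subgroup theorem [4]. They also differ sharply: their linear representations have finite image [3], and some lattices of type $\tilde C_2$ are not residually finite [25].

An exotic building may have a discrete automorphism group, and then there is no ambient group to pass to. The works above thus leave the following open.

**Problem.** *Are lattices on exotic Euclidean buildings Ulam stable? Does their second bounded cohomology vanish?*

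### 1.2 Contributions

We answer both questions positively. Below, $\Delta$ is a thick, locally finite, irreducible Euclidean building of dimension at least two. A *lattice on $\Delta$* is a countable group $\Gamma$ acting by simplicial automorphisms, with finite stabilizers, such that $\sum_C|\Gamma_C|^{-1}<\infty$. The sum runs over representatives of the orbits of chambers.

**Stability.** Our first result covers the operator norm and all unnormalized Schatten norms.

**Theorem A.** *There are absolute constants $\epsilon_0,C>0$ with the following property. Let $\Gamma$ be a lattice on $\Delta$, and let $\|\cdot\|$ be a unitarily invariant norm on $k\times k$ matrices that dominates the operator norm. If $\varphi:\Gamma\to U(k)$ is an $\epsilon$-representation for this norm and $\epsilon\le\epsilon_0$, then there is a representation $\rho:\Gamma\to U(k)$ with*
$$\|\rho(\gamma)-\varphi(\gamma)\|\le C\epsilon\qquad\text{for all }\gamma\in\Gamma.$$

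**Bounded cohomology.** The same geometric argument gives the linear statement.

**Theorem B.** *If $\Gamma$ is a lattice on $\Delta$, then $H^2_b(\Gamma;V)=0$ for every unitary or orthogonal representation $V$. In particular, $H^2_b(\Gamma;\mathbb R)=0$.*

To our knowledge, neither stability nor vanishing was known for any exotic lattice. In the algebraic case, Theorem A adds that the constants do not depend on the lattice, the field, or the rank. Consequences are listed in Section 6.3.

**From approximate cocycles to representations.** The matrices $\varphi(g^{-1}g')$ form an approximate cocycle on the full simplex with vertex set $\Gamma$. Scoccola and Perea [22] round approximate cocycles in three steps. They turn the cocycle into a family of frames, average the associated projections with a partition of unity, and project the average to a Grassmannian. Their bounds depend neither on the rank nor on the cover, but the exact cocycle they obtain is no longer constant.

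We carry out a similar construction equivariantly over three kinds of spaces: chambers at infinity, vertices of the trees at infinity, and apartments. Each gives an exact, non-constant cocycle close to $\varphi$. The main work is to show that these cocycles fit together, and that this forces them to come from one representation. It is done by an ergodic theorem (Proposition 4.2) and a gluing theorem (Theorem 5.3).

### 1.3 Related work

**Rounding by averaging.** For amenable groups, Kazhdan's theorem [15] was reproved and extended through dilations in [8, 12, 10]. Section 3 is a version over a measure space, and its norm estimates follow De Chiffre, Ozawa, and Thom [10]. Amenability of boundary actions on buildings is known in much greater generality [16].

**Dynamics on the space of flats.** Bader, Caprace, and Lécureux introduced the Cartan flows of an $\tilde A_2$-building and proved ergodicity theorems for them [3]. Our measure on flats is an instance of the prouniform measures of [4], and its boundary values are the harmonic measures of [21]. Section 4 is an argument of Hopf and Mautner type. We include it because we need all types and non-trivial coefficients, and we claim no novelty for its scalar case.

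**Vanishing from parabolic subgroups.** Monod and Shalom [19] prove vanishing by solving the problem on two parabolic subgroups and comparing the solutions. The proof in [11] follows this plan. Our gluing theorem plays the same role when there are no subgroups. Monod also uses apartments to compute the bounded cohomology of algebraic groups [18].

### 1.4 Structure of the paper

Section 2 fixes notation. Section 3 rounds approximate cocycles, Section 4 studies translations of flats, and Section 5 proves the gluing theorem. Theorems A and B are proved in Section 6, and Section 7 lists open questions. Appendix A proves three measure-theoretic lemmas.

## 2 Background

We recall the geometry we need and describe the measures we use. References for buildings are [1], [13, Chapters 9 and 10], and [26].

### 2.1 Buildings and flats

Let $(W,S)$ be the type of $\Delta$, and let $\Sigma=\mathbb R^n$ be its Coxeter complex, with $n\ge2$. Write $W=A\rtimes W_0$, where $A$ is the group of translations and $W_0$ fixes a special vertex $0$. Let $w_0$ be the longest element of $W_0$.

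Fix a sector $Q$ with apex $0$ and base chamber $d_0$. Let $R_1,\dots,R_n$ be its faces of codimension one, and let $s_i$ be the reflection fixing $R_i$. The reflection in a wall $M$ is denoted by $s_M$.

Half-spaces are always bounded by walls. A **convex set** is an intersection of half-spaces that contains a chamber, and convex hulls are taken in this sense. A wall **cuts** a convex set if the set has chambers on both sides of it. A **slab** is the region between two consecutive parallel walls. We write $Q^-$ for the convex hull of $d_0$ and $w_0Q$. Then $Q\cap Q^-=d_0$, and no wall cuts both $Q$ and $Q^-$.

A **flat** is a type-preserving isomorphism $F$ from $\Sigma$ onto an apartment of the complete apartment system of $\Delta$. Flats form a locally compact space $\mathcal F$, on which $W$ acts by $Fw=F\circ w$. The quotient $\mathcal F/W$ is the space of apartments. We use three standard facts.

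- The set on which two flats agree is a subcomplex that is convex in the Euclidean sense.
- A map from a set of chambers of $\Sigma$ to $\Delta$ that preserves Weyl distances extends to a flat [1, Theorem 5.73].
- Each panel in $F(M)$ lies in $q_M+1\ge3$ chambers, where $q_M$ depends only on the wall $M$ [20].

### 2.2 Chambers and trees at infinity

Let $\Omega$ be the space of chambers at infinity. Let $\xi(F)\in\Omega$ be the class of $F(Q)$, and put $\eta(F)=\xi(Fw_0)$. If $\xi(F)=\xi(F')$, then $F'=Fb$ on a translate of $Q$, for some $b\in A$. The map $(\xi,\eta)$ identifies $\mathcal F/A$ with the set of pairs of opposite chambers.

Let $\Omega_i$ be the space of panels at infinity of type $i$, and let $v_i:\Omega\to\Omega_i$ be the natural map. For a wall $M$ parallel to $R_i$, let $t_M(F)$ be the germ of $F(R)$, where $R\subseteq M$ is a translate of $R_i$. Two such cones have the same germ if they contain a common cone of this kind.

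For $v\in\Omega_i$, the germs pointing to $v$ are the vertices of a tree $T_v$, the **panel tree**. A slab $N$ bounded by $M$ and $M'$ gives an edge $e_N(F)$ joining $t_M(F)$ and $t_{M'}(F)$. The ends of $T_v$ are the chambers at infinity that contain $v$. A flat $F$ with $v_i(\xi(F))=v$ traces the line of $T_v$ joining $\xi(F)$ to $\xi(Fs_i)$, and every line arises in this way.

A **half-slab** of $N$ is a convex subset of $N$ containing a translate of $R_i$. We also put
$$Z_i=\{(v,t):v\in\Omega_i,\ t\text{ a vertex of }T_v\},\qquad \hat Z_i=\{(\xi,t):(v_i(\xi),t)\in Z_i\}.$$
A vertex of $T_v$ can be specified by $v$ and a vertex of $\Delta$. So these are standard Borel spaces with countable fibers over $\Omega_i$ and $\Omega$.

### 2.3 Measures

All maps are Borel, and identities between maps are meant almost everywhere. We say that $f$ **depends only on** $p$ if $f=\bar f\circ p$ for some map $\bar f$. The next three lemmas are proved in Appendix A.

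**Lemma 2.1.** *There is a measure $\mu$ on $\mathcal F$, invariant under $W$ and under type-preserving automorphisms of $\Delta$, that gives mass one to each set $\mathcal F_C=\{F:F(d_0)=C\}$. For convex sets $Y$ and $Y'$, it has the following properties.*

1. *Suppose that $Y\subseteq Y'$ and that only finitely many walls cut $Y'$ but not $Y$. Given $F|_Y$, the restriction $F|_{Y'}$ is uniformly distributed over its finitely many possible values.*
2. *Suppose that $Y\cap Y'$ contains a chamber and is cut by every wall that cuts both $Y$ and $Y'$. Then $F|_Y$ and $F|_{Y'}$ are independent given $F|_{Y\cap Y'}$. Hence a map that depends only on $F|_Y$, and also only on $F|_{Y'}$, depends only on $F|_{Y\cap Y'}$.*

We give $\Omega$, $\Omega_i$, $\mathcal F/A$, and $\mathcal F/W$ the image of the measure class of $\mu$. A subset of $Z_i$ or $\hat Z_i$ is null if its projection to $\Omega_i$ or $\Omega$ is null.

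**Lemma 2.2.**

1. *If a Borel property of $F|_Q$ holds for almost every $F$, then, for almost every $\xi$, it holds for all $F$ with $\xi(F)=\xi$.*
2. *The image of the class of $\mu$ under $(\xi,\eta)$ is the product measure class on $\Omega\times\Omega$.*

Fix $i$, and let $M$ and $N$ range over the walls and slabs parallel to $R_i$. The group $W_i=\langle A,s_i\rangle$ acts on pairs by $(F,M)w=(Fw,w^{-1}M)$, and likewise for slabs.

**Lemma 2.3.**

1. *Let $f(F,M)$ be $A$-invariant. Suppose that $f(\cdot,M)$ depends only on $F|_{bQ}$, for every $M$ and every $b\in A$. Then $f$ depends only on $(\xi(F),t_M(F))$.*
2. *Let $f(F,N)$ be $W_i$-invariant. Suppose that $f(\cdot,N)$ depends only on $F|_{N'}$, for every $N$ and every half-slab $N'$ of $N$. Then $f$ depends only on $(v_i(\xi(F)),e_N(F))$.*

## 3 Approximate and exact cocycles

In this section we round an approximate representation to an exact cocycle over any amenable space. Here and in Section 4, the lattice $\Gamma$ preserves types. We fix $\varphi$ and $\|\cdot\|$ as in Theorem A. The notation $O(\epsilon)$ hides only absolute constants, and $\epsilon$ is assumed smaller than an absolute constant.

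### 3.1 Averaging

**Definition 3.1.** A **$\Gamma$-space** is a standard Borel space $X$ with an action of $\Gamma$ and an invariant measure class. It is **amenable** if there are maps $m_r:X\to\mathrm{Prob}(\Gamma)$ such that $\|\gamma m_r(x)-m_r(\gamma x)\|_1\to0$ as $r\to\infty$, for all $\gamma$ and $x$.

The maps $m_r$ take the place of a partition of unity.

**Construction 3.2.** Let $X$ be amenable, and let $f$ be a bounded map from $X\times\Gamma$ to a separable Hilbert space. Define $\mathbb E_hf(x,h)$ as the weak$^*$ limit in $L^\infty(X)$ of $\sum_h m_r(x)(h)f(x,h)$, along a fixed free ultrafilter. ◁

This average preserves closed convex sets and commutes with multiplication by bounded functions of $x$. It is also equivariant: if $f'(\gamma x,\gamma h)=f(x,h)$ for some $\gamma$, then $(\mathbb Ef')(\gamma x)=(\mathbb Ef)(x)$.

**Lemma 3.3.** *The spaces $\Omega$, $Z_i$, $\hat Z_i$, $\mathcal F/A$, and $\mathcal F/W$ are amenable.*

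*Proof.* Fix a vertex $o$ of $\Delta$ of the same type as $0$. To a point $x$ of $\Omega$, $Z_i$, or $\mathcal F/W$, attach in a Borel way a Euclidean cone $P_x\subseteq\Delta$. It is, respectively, the sector with apex $o$ in the class $x$, a cone representing the germ, or the apartment itself. Let $m_r'(x)$ be the uniform measure on the vertices of $P_x$ within distance $r$ of $o$, or $\delta_o$ if there are none.

If $P_x$ has dimension $d$, the number of these vertices has order $r^d$. The cones $\gamma P_x$ and $P_{\gamma x}$ contain a common translate of either one. So the supports of $\gamma m'_r(x)$ and $m'_r(\gamma x)$ differ in at most a constant times $r^{d-1}$ vertices.

Since stabilizers are finite, there is an equivariant map from vertices to $\mathrm{Prob}(\Gamma)$. Composing with it gives $m_r$. For $\hat Z_i$ and $\mathcal F/A$, pull back $m_r$ from $\Omega$. ∎

### 3.2 Frames and projections

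An **exact cocycle** on $X$ is a map $c:\Gamma\times X\to U(k)$ with $c(\gamma\gamma',x)=c(\gamma,\gamma'x)c(\gamma',x)$. It is **$\delta$-close** to $\varphi$ if $\|c(\gamma,x)-\varphi(\gamma)\|\le\delta$ for all $\gamma$ and almost all $x$.

**Construction 3.4.** Let $X$ be amenable, and put
$$K_x(g,g')=\mathbb E_h\,\varphi(h^{-1}g)^*\varphi(h^{-1}g').$$
For almost every $x$, this is a positive semidefinite kernel on $\Gamma$, with $K_x(g,g)=1$ and $K_{\gamma x}(\gamma g,\gamma g')=K_x(g,g')$. It defines a measurable field of Hilbert spaces $\mathcal K_x$, spanned by the images of isometries $\Phi_{x,g}:\mathbb C^k\to\mathcal K_x$ with $\Phi_{x,g}^*\Phi_{x,g'}=K_x(g,g')$. The group acts by unitaries $\gamma:\mathcal K_x\to\mathcal K_{\gamma x}$ satisfying $\gamma\Phi_{x,g}=\Phi_{\gamma x,\gamma g}$. ◁

Write $\Phi_x=\Phi_{x,1}$. Since $\varphi$ is an $\epsilon$-representation,
$$\|\Phi_x^*\Phi_{x,g}-\varphi(g)\|\le\epsilon. \tag{3.1}$$

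**Proposition 3.5.** *Every amenable $\Gamma$-space carries an exact cocycle that is $O(\epsilon)$-close to $\varphi$.*

*Proof.* Define $B_x=\mathbb E_g\,\Phi_{x,g}\Phi_{x,g}^*$ by averaging matrix coefficients with respect to the spanning vectors. The field $B$ is equivariant, and $0\le B_x\le1$.

By (3.1), $\|\Phi_{x,g}-\Phi_x\varphi(g)\|_{\rm op}^2\le2\epsilon$. Hence $\|B_x-\Phi_x\Phi_x^*\|_{\rm op}\le2\sqrt{2\epsilon}$. So the spectral projection $P_x$ of $B_x$ for the interval $(1/2,1]$ has rank $k$. The field $P$ is equivariant.

Put $D_x=\Phi_x^*(1-P_x)\Phi_x$. Since $1-P_x\le2(1-B_x)$, we have
$$0\le D_x\le2\,\mathbb E_g\big(1-\Phi_x^*\Phi_{x,g}\Phi_{x,g}^*\Phi_x\big).$$
Thus $\|D_x\|\le4\epsilon$, by (3.1). The map $\Psi_x=P_x\Phi_x(1-D_x)^{-1/2}$ is an isometry onto the range of $P_x$. It follows that $c(\gamma,x)=\Psi_{\gamma x}^*\,\gamma\,\Psi_x$ is an exact cocycle. Moreover,
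$$(1-D_{\gamma x})^{1/2}\,c(\gamma,x)\,(1-D_x)^{1/2}=\Phi_{\gamma x}^*\Phi_{\gamma x,\gamma}-E_1^*E_2,$$
where $E_1=(1-P_{\gamma x})\Phi_{\gamma x}$ and $E_2=\gamma(1-P_x)\Phi_x$. Every unitarily invariant norm satisfies
$$\|E_1^*E_2\|\le\tfrac12\big(\|E_1^*E_1\|+\|E_2^*E_2\|\big),$$
see [10, Section 2]. Here the right side is at most $4\epsilon$. The result now follows from (3.1). ∎

### 3.3 Intertwiners

An **intertwiner** from $c$ to $c'$ is a map $T:X\to U(k)$ with $c'(\gamma,x)T(x)=T(\gamma x)c(\gamma,x)$.

**Lemma 3.6.** *Let $c$ and $c'$ be exact cocycles on an amenable space, both $O(\epsilon)$-close to $\varphi$. There is an intertwiner $T$ from $c$ to $c'$ with $\|T-1\|=O(\epsilon)$.*

*Proof.* Put $f(x,h)=c'(h,h^{-1}x)\,c(h,h^{-1}x)^*$. Then $\|f-1\|=O(\epsilon)$ and $f(\gamma x,\gamma h)=c'(\gamma,x)f(x,h)c(\gamma,x)^*$. So $\mathbb E_hf$ is invertible, is within $O(\epsilon)$ of $1$, and satisfies the intertwining identity. Take its unitary polar factor. ∎

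## 4 Translations of flats

We show that a map on $\mathcal F$ that is invariant under a single translation is very constrained. The translation may be parallel to a wall, and this is the case we will need.

Choose $\chi:\mathcal F\to[0,1]$ with $\sum_\gamma\chi(\gamma F)=1$. For a $\Gamma$-invariant function $f\ge0$, put $I(f)=\int\chi f\,d\mu$. This does not depend on $\chi$, so $I$ is $W$-invariant. Taking $\chi=|\Gamma_C|^{-1}$ on $\mathcal F_C$ for orbit representatives $C$, and $\chi=0$ elsewhere, shows that $I(1)<\infty$.

**Lemma 4.1.** *Let $Y$ be convex, and let $b\in A$ be such that the sets $b^rY$ increase to $\Sigma$. Let $\sigma(\gamma,F)$ be unitary operators on a separable Hilbert space $V$ that are $A$-invariant in $F$ and depend only on $F|_Y$. Suppose that $f:\mathcal F\to V$ is bounded and that*
$$f(\gamma F)=\sigma(\gamma,F)f(F),\qquad f(Fb)=\lambda f(F),$$
*with $|\lambda|=1$. Then $f$ depends only on $F|_Y$.*

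*Proof.* Let $f_r$ be the conditional expectation of $f$ given $F|_{b^rY}$. It has the same equivariance as $f$, so $|f-f_r|^2$ is $\Gamma$-invariant. Since $f_r(F)=\lambda^{-r}f_0(Fb^r)$, we get $I(|f-f_r|^2)=I(|f-f_0|^2)$. The left side tends to zero, by martingale convergence and dominated convergence. ∎

**Proposition 4.2.** *Let $\pi$ be a unitary or orthogonal representation of $\Gamma$ on a separable Hilbert space $V$, and let $a\in A$ be non-trivial. If $f:\mathcal F\to V$ is bounded, $f(\gamma F)=\pi(\gamma)f(F)$, and $f(Fa)=f(F)$, then $f$ is constant.*

*Proof.* Let $M$ be a wall not parallel to $a$. We first show that $f$ is invariant under $s_M$. By Lemma 4.1, applied with $b=a^{\pm1}$, the map $f$ depends only on $F|_Y$ for each half-space $Y$ whose wall is parallel to $M$. Let $N^+$ and $N^-$ be the slabs adjacent to $M$. By Lemma 2.1(2), $f$ depends only on $F|_{N^+}$, and also only on $F|_{N^-}$.

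Fix a panel $p\subseteq M$, with adjacent chambers $d^\pm\subseteq N^\pm$. By convexity, $F|_{N^\pm}$ is determined by $F|_M$ and $F(d^\pm)$. Condition on $F|_M$. By Lemma 2.1(1), each of $F(d^+)$ and $F(d^-)$ is then uniform, given the other, among the remaining chambers on $F(p)$. There are at least three chambers on $F(p)$, so every ordered pair of distinct ones has positive probability.

Thus a function of the first chamber agrees with a function of the second on all such pairs. Since there are at least three chambers, both functions are constant. So $f$ depends only on $F|_M$, and it is $s_M$-invariant.

Now let $M$ be parallel to $a$. The normals to the walls not parallel to $a$ span a non-zero $W_0$-invariant subspace, which is all of $\mathbb R^n$ by irreducibility. So one such wall $M'$ is not orthogonal to $M$. Then $M''=s_{M'}M$ is not parallel to $a$, and $s_M=s_{M'}s_{M''}s_{M'}$. This proves that $f$ is $W$-invariant.

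By Lemma 4.1, $f$ depends only on $F|_Q$. By $w_0$-invariance, it also depends only on $F|_{Q^-}$. Lemma 2.1(2) gives $f(F)=\bar f(F(d_0))$. Invariance under $S$ shows that $\bar f$ takes equal values on adjacent chambers, so it is constant. ∎

The next lemma is the only step that would fail for approximate representations of infinite dimension.

**Lemma 4.3.** *Let $c$ be an exact cocycle on $\Omega$, and let $a\in A$ be non-trivial. Let $u$ be a bounded map from $\mathcal F$ to $k\times k$ matrices such that*
$$u(Fa)=u(F),\qquad u(\gamma F)=c(\gamma,\xi(F))\,u(F)\,c(\gamma,\xi(F))^*.$$
*Then $u$ depends only on $F|_{bQ}$, for every $b\in A$.*

*Proof.* Let $\mathcal U$ be the vector space of all such maps. For $u,u'\in\mathcal U$, the function $\operatorname{tr}(u^*u')$ is constant, by Proposition 4.2. This defines an inner product on $\mathcal U$. An orthonormal family is orthonormal at almost every point, so $\dim\mathcal U\le k^2$.

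The abelian group $A$ acts unitarily on $\mathcal U$, so $\mathcal U$ is spanned by joint eigenvectors. Apply Lemma 4.1 to each eigenvector, with $Y=bQ$ and a translation pointing into the interior of $w_0Q$. ∎

## 5 Gluing

This section concerns only the building, and no lattice appears in it. We show that trivializations attached to the vertices of the panel trees can be assembled into a global one. Let $H$ be a Polish group.

**Definition 5.1.** A **gluing datum** consists of an $A$-invariant map $\iota:\mathcal F\to H$ and maps $J_i:\hat Z_i\to H$, for $1\le i\le n$, such that
$$J_i(\xi(F),t)\,\iota(F)=J_i(\xi(Fs_i),t)\,\iota(Fs_i) \tag{5.1}$$
for almost every $F$, every $i$, and every vertex $t$ on the line traced by $F$ in $T_{v_i(\xi(F))}$.

We first remove the dependence on $t$.

**Lemma 5.2.** *Given a gluing datum, there are maps $D_i:\Omega\to H$ such that*
$$D_i(\xi(F))\,\iota(F)=D_i(\xi(Fs_i))\,\iota(Fs_i). \tag{5.2}$$

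*Proof.* Fix $i$, and choose a base vertex $t_0(v)$ of $T_v$ in a Borel way. For an edge $e$, let $e^-$ be the endpoint nearer to $t_0(v)$ and let $e^+$ be the other one. Put
$$G(\xi,e)=J_i(\xi,e^+)\,J_i(\xi,e^-)^{-1}.$$
By (5.1), $G(\xi(F),e)=G(\xi(Fs_i),e)$ for each edge $e$ on the line of $F$. So the map $f(F,N)=G(\xi(F),e_N(F))$ is $W_i$-invariant.

Let $N'$ be a half-slab of $N$. Let $Y$ be the intersection of the half-spaces that contain both $N'$ and a translate of $Q$. Define $Y'$ in the same way, using $s_iQ$. Each of these sets is an intersection of finitely many half-spaces, so $Y$ contains a translate of $Q$ and $Y'$ contains a translate of $s_iQ$. Hence $f(\cdot,N)$ depends only on $F|_Y$, and also only on $F|_{Y'}$.

A half-space containing $N'$ contains a translate of $R_i$, and therefore a translate of $Q$ or of $s_iQ$. So it contains $Y$ or $Y'$. It follows that $Y\cap Y'=N'$, and that every wall cutting both $Y$ and $Y'$ cuts $N'$. By Lemma 2.1(2), $f(\cdot,N)$ depends only on $F|_{N'}$.

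Lemma 2.3(2) now gives a map $\bar G$ such that
$$G(\xi,e)=\bar G(v_i(\xi),e) \tag{5.3}$$
whenever $(\xi,e)=(\xi(F),e_N(F))$, for almost every $F$ and every $N$. Every pair $(\xi,e)$ has this form for some $F$ and $N$. After a translation we may assume that $N\cap Q$ is a half-slab, and then the pair is determined by $N$ and $F|_Q$. By Lemma 2.2(1), equation (5.3) holds for almost every $\xi$ and *all* edges $e$ of $T_{v_i(\xi)}$.

Put $D_i(\xi)=J_i(\xi,t_0(v_i(\xi)))$. Multiplying (5.3) along the path from the base vertex to $t$ gives
$$J_i(\xi,t)=j(v_i(\xi),t)\,D_i(\xi)$$
for some map $j:Z_i\to H$. Since $v_i(\xi(F))=v_i(\xi(Fs_i))$, the factor $j$ cancels in (5.1). ∎

**Theorem 5.3.** *Given a gluing datum, there is a map $g:\Omega\to H$ such that $F\mapsto g(\xi(F))\,\iota(F)$ is $W$-invariant. This map is unique up to left multiplication by a constant.*

*Proof.* The map $\iota(F)\iota(Fw_0)^{-1}$ is $A$-invariant, so it can be written as $T(\xi(F),\eta(F))$. By Lemma 2.2(2), $T$ is defined almost everywhere on $\Omega\times\Omega$.

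Fix $i$, and choose a reduced expression $w_0=s_is_{i_2}\cdots s_{i_\ell}$. Put $F_1=Fs_i$ and $F_r=F_{r-1}s_{i_r}$, so that $F_\ell=Fw_0$. Write $\xi=\xi(F)$, $\eta=\eta(F)$, and $\xi_r=\xi(F_r)$. Repeated use of (5.2) gives
$$D_i(\xi)\,T(\xi,\eta)=D_i(\xi_1)\prod_{r=2}^{\ell}D_{i_r}(\xi_{r-1})^{-1}D_{i_r}(\xi_r),$$
with the factors ordered from left to right.

The chamber $\xi_1$ is the projection of $\eta$ to the panel $v_i(\xi)$. The chambers $\xi_1,\dots,\xi_\ell$ form the unique gallery of reduced type $(i_2,\dots,i_\ell)$ from $\xi_1$ to $\eta$. So the right side has the form $\Lambda_i(v_i(\xi),\eta)$.

By Fubini's theorem, we can fix $\eta$ so that these identities hold for every $i$ and almost every $\xi$. Define $g(\xi)=T(\xi,\eta)^{-1}$. For every $i$,
$$g(\xi)=\Lambda_i(v_i(\xi),\eta)^{-1}D_i(\xi).$$
By (5.2), the map $g(\xi(F))\iota(F)$ is invariant under every $s_i$. It is also $A$-invariant, and hence $W$-invariant.

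If $g'$ is another solution, then $h=g'g^{-1}$ satisfies $h(\xi(F))=h(\eta(F))$. By Lemma 2.2(2), $h$ is constant. ∎

## 6 Stability and bounded cohomology

We now build gluing data from an approximate representation and from a bounded cocycle.

### 6.1 Stability

*Proof of Theorem A.* Assume first that $\Gamma$ preserves types. By Lemma 3.3 and Proposition 3.5, there are exact cocycles $c_\Omega$ on $\Omega$, $c_i$ on $Z_i$, and $c_{\rm ap}$ on $\mathcal F/W$, all $O(\epsilon)$-close to $\varphi$. We use the same names for their pullbacks. Lemma 3.6 gives intertwiners

- $\iota$ from $c_{\rm ap}$ to $c_\Omega$, over $\mathcal F/A$;
- $J_i^0$ from $c_\Omega$ to $c_i$, over $\hat Z_i$.

All of them are within $O(\epsilon)$ of $1$.

*Constructing a gluing datum.* For a wall $M$ parallel to $R_i$, put
$$L(F,M)=J_i^0(\xi(F),t_M(F))\,\iota(F),\qquad z(F,M)=L(F,M)^{-1}L(Fs_M,M).$$
The flats $F$ and $Fs_M$ have the same apartment and the same germ $t_M$. So $z(\cdot,M)$ intertwines $c_{\rm ap}$ with itself. The map $z$ is $A$-invariant on pairs, is within $O(\epsilon)$ of $1$, and satisfies $z(Fs_M,M)=z(F,M)^{-1}$. Using the principal square root, we get
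$$(Lz^{1/2})(Fs_M,M)=(Lz\,z^{-1/2})(F,M)=(Lz^{1/2})(F,M). \tag{6.1}$$

Put $u(F,M)=\iota(F)\,z(F,M)^{1/2}\,\iota(F)^{-1}$. The map $u(\cdot,M)$ intertwines $c_\Omega$ with itself. It is invariant under the translations preserving $M$, and there is a non-trivial one because $n\ge2$. By Lemmas 4.3 and 2.3(1),
$$u(F,M)=\bar u(\xi(F),t_M(F))$$
for some $\bar u:\hat Z_i\to U(k)$. Put $J_i=J_i^0\,\bar u$. Then $J_i(\xi(F),t_M(F))\,\iota(F)=(Lz^{1/2})(F,M)$. Since $s_M\in s_iA$, equation (6.1) says that $\iota$ and the $J_i$ form a gluing datum.

*Constructing the representation.* Let $g$ be given by Theorem 5.3. For $\gamma\in\Gamma$, we have
$$g(\gamma\xi(F))\,c_\Omega(\gamma,\xi(F))\,\iota(F)=g(\xi(\gamma F))\,\iota(\gamma F)\,c_{\rm ap}(\gamma,F),$$
and the right side is $W$-invariant. By uniqueness, there is $\rho(\gamma)\in U(k)$ with
$$g(\gamma\xi)\,c_\Omega(\gamma,\xi)=\rho(\gamma)\,g(\xi). \tag{6.2}$$
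The cocycle identity shows that $\rho$ is a representation.

We also have $g(\eta(F))^{-1}g(\xi(F))=\iota(Fw_0)\iota(F)^{-1}$. By Lemma 2.2(2), $\|g(\eta)^{-1}g(\xi)-1\|=O(\epsilon)$ for almost every pair $(\xi,\eta)$. After multiplying $g$ by a constant, we may therefore assume that $\|g-1\|=O(\epsilon)$. Then (6.2) gives $\|\rho(\gamma)-\varphi(\gamma)\|=O(\epsilon)$ for all $\gamma$.

*The general case.* Let $\Gamma_0$ be the finite-index subgroup that preserves types, and let $\rho_0$ be its representation just constructed. Choose representatives $\tau(y)$ of the cosets $y\in\Gamma/\Gamma_0$. Then
$$c(\gamma,y)=\varphi(\tau(\gamma y))\,\rho_0\big(\tau(\gamma y)^{-1}\gamma\,\tau(y)\big)\,\varphi(\tau(y))^*$$
is an exact cocycle that is $O(\epsilon)$-close to $\varphi$. It defines a representation $\Pi$ of $\Gamma$ on $\ell^2(\Gamma/\Gamma_0;\mathbb C^k)$. Let $\Phi$ be the natural isometry from $\mathbb C^k$ onto the constant functions.

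The frames $\Phi_g=\Pi(g)\Phi$ satisfy (3.1) with $O(\epsilon)$ in place of $\epsilon$. Repeat the proof of Proposition 3.5 with $X$ a point, replacing $\mathbb E$ by the Haar average over the compact closure of $\Pi(\Gamma)$. An exact cocycle over a point is a representation. ∎

### 6.2 Bounded cohomology

*Proof of Theorem B.* Restriction to a finite-index subgroup is injective in bounded cohomology, so we may assume that $\Gamma$ preserves types. Let $\beta:\Gamma^3\to V$ be a bounded homogeneous cocycle for the representation $\pi$. As $\Gamma$ is countable, we may assume that $V$ is separable.

On an amenable space $X$, put $B_x(g,g')=\mathbb E_h\beta(h,g,g')$ and $c(\gamma,x)=B_{\gamma x}(1,\gamma)$. Then $c$ is bounded, and the cocycle identity for $\beta$ gives
$$\pi(\gamma)c(\gamma',x)-c(\gamma\gamma',x)+c(\gamma,\gamma'x)=\beta(1,\gamma,\gamma\gamma'). \tag{6.3}$$
If $c$ and $c'$ are bounded solutions of (6.3), then $T(x)=\mathbb E_h(c'-c)(h,h^{-1}x)$ is bounded and satisfies
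$$T(\gamma x)-\pi(\gamma)T(x)=c'(\gamma,x)-c(\gamma,x).$$
These two facts replace Proposition 3.5 and Lemma 3.6. As in Section 6.1, they give bounded maps $c_\Omega$, $c_i$, $c_{\rm ap}$, $\iota$, and $J_i^0$, now with values in $V$.

Put $L(F,M)=J^0_i(\xi(F),t_M(F))+\iota(F)$ and $z(F,M)=L(Fs_M,M)-L(F,M)$. The map $z(\cdot,M)$ is $\pi$-equivariant and invariant under the translations preserving $M$. By Proposition 4.2, it is constant. It changes sign under $s_M$, so it is zero. Thus $\iota$ and the $J_i^0$ form a gluing datum for the additive group of $V$.

Let $g$ be given by Theorem 5.3. Since $g(\xi(F))-g(\eta(F))=\iota(Fw_0)-\iota(F)$, Lemma 2.2(2) shows that $g$ is essentially bounded. The map $\xi\mapsto\pi(\gamma)^{-1}\big(g(\gamma\xi)+c_\Omega(\gamma,\xi)\big)$ solves the same gluing problem as $g$. By uniqueness,
$$\psi(\gamma)=g(\gamma\xi)+c_\Omega(\gamma,\xi)-\pi(\gamma)g(\xi)$$
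does not depend on $\xi$. The map $\psi$ is bounded, and (6.3) gives
$$\pi(\gamma)\psi(\gamma')-\psi(\gamma\gamma')+\psi(\gamma)=\beta(1,\gamma,\gamma\gamma').$$
So $\beta$ is the coboundary of a bounded cochain. ∎

### 6.3 Consequences

**Corollary 6.1.** *Let $\Gamma$ be a lattice on $\Delta$, and let $\epsilon\le\epsilon_0$.*

1. *Every quasi-cocycle of $\Gamma$ with unitary coefficients is at bounded distance from a cocycle. Stable commutator length vanishes on $[\Gamma,\Gamma]$.*
2. *If $\Gamma$ is cocompact and $\Delta$ is exotic of type $\tilde A_2$, then every $\epsilon$-representation is within $C\epsilon$ of a representation with finite image.*
3. *If $\Gamma$ is cocompact and has no non-trivial finite quotient, then every $\epsilon$-representation is within $C\epsilon$ of the constant map $1$.*

*Proof.* Part (1) follows from Theorem B and Bavard duality [5]. For (2), every finite-dimensional representation of such a lattice has finite image [3]. For (3), the group is finitely generated, so its linear images are residually finite by Malcev's theorem, and hence trivial. In both cases, apply Theorem A. ∎

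## 7 Future work

**Other metrics.** Theorem A does not cover the normalized Hilbert–Schmidt norm or the Hamming metric on permutations. In those settings one must allow the dimension to change [2, 10], and our intertwiners need no longer be invertible. We have not extended the gluing argument to that situation.

**Higher degrees.** The gluing theorem is tailored to degree two. We do not know whether $H^3_b(\Gamma;\mathbb R)$ vanishes for exotic lattices.

**Infinite dimensions.** Stability on all Hilbert spaces characterizes amenability [14], so the restriction to finite $k$ cannot simply be dropped. It would be interesting to know whether Theorem A holds for unitary groups of finite von Neumann algebras.

## A Technical details

### A.1 The measure on flats

*Proof of Lemma 2.1.* Write $\mathcal M(Y)$ for the set of walls cutting $Y$. Let $Y\subsetneq Y'$ be convex. There are adjacent chambers $d\subseteq Y$ and $d'\subseteq Y'$ with $d'\not\subseteq Y$. The wall $M$ between them does not cut $Y$. The convex hull $Y_1$ of $Y$ and $d'$ satisfies $\mathcal M(Y_1)=\mathcal M(Y)\cup\{M\}$.

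Given $F|_Y$, send $d'$ to any of the $q_M$ chambers on $F(d\cap d')$ other than $F(d)$. Since $Y$ lies on one side of $M$, the resulting map preserves Weyl distances, so it extends to a flat. By convexity, the choice determines that flat on $Y_1$.

By induction, if $Y\subseteq Y'$ are finite, then $F|_Y$ has exactly $\prod q_M$ extensions to $Y'$, the product being over $\mathcal M(Y')\setminus\mathcal M(Y)$. So the formula
$$\mu\{F':F'|_Y=F|_Y\}=\prod_{M\in\mathcal M(Y)}q_M^{-1},$$
for finite convex $Y$, is consistent. It defines a measure with the stated invariance.

For infinite $Y$, the chamber $F(d')$ is uniform given $F|_K$, for every finite convex $K$ with $d\subseteq K\subseteq Y$. So it is uniform given $F|_Y$. Induction gives (1).

For (2), suppose first that $Y$ and $Y'$ are finite. Their convex hull is cut exactly by $\mathcal M(Y)\cup\mathcal M(Y')$. So the number of extensions of $F|_{Y\cap Y'}$ to the hull is the product of the numbers of extensions to $Y$ and to $Y'$. An extension to the hull is determined by these two restrictions, and independence follows.

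In general, take finite convex sets $K\subseteq Y$ and $K'\subseteq Y'$ containing a fixed chamber of $Y\cap Y'$. Every sufficiently large finite convex set $B\subseteq Y\cap Y'$ is cut by all walls that cut both $K$ and $K'$. The hulls of $K\cup B$ and $K'\cup B$ then meet in $B$, and the finite case applies to them. So $F|_K$ and $F|_{K'}$ are independent given $F|_B$. Let $B$, and then $K$ and $K'$, increase, and use martingale convergence. ∎

### A.2 Null sets at infinity

*Proof of Lemma 2.2.* (1) Let $E$ be the null set of flats for which the property fails. For $b'\in A$ with $b'Q\subseteq Q$, only finitely many walls cut $Q$ but not $b'Q$. By Lemma 2.1(1), the set $E_{b'}$ of flats agreeing on $b'Q$ with a member of $E$ is null. If $\xi(F)\in\xi(E)$, then $Fb\in E_{b'}$ for some $b$ and $b'$. So $\xi^{-1}(\xi(E))$ lies in a countable union of null sets.

(2) Let $\Omega_C^+$ and $\Omega_C^-$ be the images of $\mathcal F_C$ under $\xi$ and $\eta$. On $\mathcal F_C$, the restrictions $F|_Q$ and $F|_{Q^-}$ are independent. By part (1) and Lemma 2.1(1), the laws of $\xi$ and $\eta$ are equivalent to the restrictions of the class of $\Omega$ to $\Omega_C^+$ and $\Omega_C^-$. It thus suffices to prove that the sets $\Omega_C^+\times\Omega_C^-$ cover almost every pair.

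Let $x$ be the vertex of $C$ of the same type as $0$. Suppose that the sector from $x$ to $\eta$ starts with a chamber opposite to $C$ in the link of $x$. By the gate property of residues, this sector and $C$ lie in a common apartment, and $\eta\in\Omega_C^-$.

Fix $\eta\in\Omega$, and let $b\in A$ point into the interior of $Q$. For large $r$, the sets $Y_r=Q\cap b^rw_0Q$ are convex, and they increase to $Q$. No wall through $b^r0$ cuts $Y_r$. By the count in Section A.1, given $F|_{Y_r}$, the chamber $F(b^rd_0)$ is uniform among the chambers opposite to $F(b^rw_0d_0)$ in the link of $F(b^r0)$.

In a thick spherical building, any two chambers have a common opposite [23, 3.30]. So one possible value $D$ of $F(b^rd_0)$ satisfies $\eta\in\Omega_D^-$. When it occurs, $\xi(F)\in\Omega_D^+$. Its conditional probability is bounded below independently of $r$. By Lévy's zero-one law, almost every $F$ satisfies $(\xi(F),\eta)\in\bigcup_D\Omega_D^+\times\Omega_D^-$. Fubini's theorem concludes the proof. ∎

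### A.3 Maps of germs

*Proof of Lemma 2.3.* In each case, choose a decreasing cofinal sequence $Y_r$ of translates of $Q$ or of half-slabs. Write $f=f_r(F|_{Y_r})$ almost everywhere. Replace $f$ by the eventual value of this sequence, or by a fixed default value if there is none. Now $f$ takes the same value on flats that agree on some $Y_r$.

The relevant countable group, $A$ or $W_i$, permutes these equivalence classes. Resetting $f$ to the default value on the null union of the orbits where it is not constant makes it strictly invariant. A Borel map that is constant on the fibers of a Borel map between standard Borel spaces factors through it in a Borel way. It remains to identify the fibers.

(1) Suppose that $(F,M)$ and $(F',M')$ give the same pair $(\xi,t)$. Then $F'=Fb$ on a translate of $Q$, for some $b\in A$. The lines of $F$ and $F'$ both contain the ray from $t$ to $\xi$. Comparing distances from $t$ to a far vertex of this ray gives $bM'=M$. So $f(F',M')=f(Fb,b^{-1}M)=f(F,M)$.

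(2) Suppose that $(F,N)$ and $(F',N')$ give the same pair $(v,e)$. By convexity, $F^{-1}F'$ is defined on a half-slab of $N'$ and maps it into $N$. This map preserves types, so it extends to an element $w\in W$ with $wN'=N$. The linear part of $w$ preserves $R_i$, so $w\in W_i$. Hence $f(F',N')=f(Fw,w^{-1}N)=f(F,N)$. ∎
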